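\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{utheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title{Quotients of special groups and the cohomology of profinite completions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finitely presented group is the quotient of a virtually compact special group by a finitely generated normal subgroup. We prove that, if the normal subgroup is of type $\FP_\infty$, then the quotient is residually finite, and so is every extension of a finitely generated residually finite group by it. The quotient is also virtually residually $p$ for every prime $p$. If it has finite virtual cohomological dimension, then both it and the normal subgroup have the same cohomology as their profinite completions. The last assertion is a case of a converse to Serre's theorem on extensions of good groups.
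\end{abstract}

\section{Introduction}

Let $G$ be a group with profinite completion $\hat G$. We say that $G$ belongs to the class $\mathcal A_n$ if the natural map $H^i_c(\hat G,A)\to H^i(G,A)$ is bijective for every finite $G$-module $A$ and every $i\le n$. A group lying in all of these classes is called \emph{good}. The notion is due to J-P. Serre \cite[I.2.6]{serre}. Following K. Lorensen \cite{lorensen}, we call a residually finite group in $\mathcal A_2$ \emph{highly residually finite}. These are exactly the groups $G$ such that every extension of a finitely generated residually finite group by $G$ is residually finite.

The known examples of good groups are largely obtained by building upward from smaller ones. An extension of a good group of type $\FP_\infty$ by a good group is good, and so are suitable amalgams and HNN extensions. In this way Lorensen proved that right-angled Artin groups are good. The work of F. Haglund and D. Wise \cite{hw} carries his result over to all virtually compact special groups, a class which, by I. Agol's theorem \cite{agol}, contains every cubulated hyperbolic group.

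In this paper we go in the opposite direction. Given an extension
$$N\rightarrowtail G\twoheadrightarrow Q$$
in which $G$ is good and residually finite, we ask whether $N$ and $Q$ must be so as well. If $N$ is only finitely generated, then nothing can be said about $Q$. Indeed, by Haglund and Wise's version \cite{hw} of the Rips construction \cite{rips}, every finitely presented group occurs as $Q$ with $G$ virtually compact special and $N$ finitely generated; see \cite{arenas} for examples of large dimension. Stronger finiteness conditions do not make $N$ geometrically tame, either. A normal subgroup of type $\FP_\infty$ in a special group may fail to be finitely presented \cite{bb}, and it may fail to be hyperbolic although the ambient group is hyperbolic \cite{imm,gm}. Our main result is that such subgroups are nevertheless tame from the profinite point of view. In particular, there is no Rips construction in special groups with a kernel of type $\FP_\infty$.

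\begin{utheorem}
Let $N\rightarrowtail G\twoheadrightarrow Q$ be a group extension in which $G$ is virtually compact special and $N$ is of type $\FP_\infty$.

(i) The group $Q$ is highly residually finite. Moreover, $Q$ is virtually residually $p$ for every prime $p$, and hence virtually torsion-free.

(ii) The subgroup $N$ is closed in the profinite topology of $G$, and the sequence $1\to\hat N\to\hat G\to\hat Q\to1$ is exact.

(iii) If $Q$ has finite virtual cohomological dimension, then $N$ and $Q$ are good.
\end{utheorem}

Part (iii) does not depend on cube complexes. In Section 2 we prove a converse to the extension theorem for good groups: if $N$ is of type $\FP_\infty$, and $G$ and $Q$ have finite virtual cohomological dimension, then $G$ is good \emph{if and only if} $N$ and $Q$ are good. The proof is a profinite counterpart of the argument by which A. Borel and Serre \cite{bs} showed that Euclidean space has no nontrivial fibration with compact fibres.

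Goodness does not imply residual finiteness, and the other parts need a different method. In Section 3 we let $Q$ act on the homology of $N$ with coefficients in the finite quotients of $G$, and we show that these actions separate the elements of $Q$ whenever $N$ has nonzero $L^2$-homology. Actions on the first homology of finite covers were used in a similar way for mapping class groups by T. Koberda \cite{koberda}, and L\"uck's approximation theorem was applied to normal subgroups and profinite completions by M. Bridson and A. Reid \cite{br}. Our criterion holds in every dimension and in every finitely generated residually finite group. It implies that, if the $n$th $L^2$-Betti number of such a group is nonzero, then all its normal subgroups of type $\FP_n$ are closed.

Section 4 deals with the case in which $N$ has no $L^2$-homology. Here we use the fibring theorem of D. Kielak \cite{kielak}, as extended by A. Jaikin-Zapirain \cite{jz} and S. Fisher \cite{fisher}. The point is that a finite-index subgroup of $N$ can be made to fibre by means of a character that is defined on a finite-index subgroup of $G$. This lowers the dimension of $N$ at the cost of replacing $Q$, up to finite index, by $Q\times\mathbb Z$, and the theorem follows by induction.

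\begin{notation}{\rm
The symbols $\leq_f$ and $\unlhd_f$ denote a subgroup and a normal subgroup of finite index. The letter $k$ always stands for $\mathbb Q$ or $\mathbb F_p$. We write $\FP_n(k)$ for type $\FP_n$ over $k$ and $\cd_k$ for cohomological dimension over $k$. If no ring is named, it is $\mathbb Z$. Thus type $\FP_\infty$ implies type $\FP_\infty(k)$. Resolutions consist of left modules, and coefficients in homology are right modules.}
\end{notation}

\section{A converse to the extension theorem for good groups}

We start by recalling three facts. They are numbered 2.4, 2.5 and 2.10 in the February 2008 version of \cite{lorensen}, and the first two go back to \cite[I.2.6]{serre}.

\begin{proposition}[Serre, Lorensen]\label{known}
Let $N\rightarrowtail G\twoheadrightarrow Q$ be a group extension.

(i) If $Q$ is in $\mathcal A_2$ and $N$ is finitely generated, then $1\to\hat N\to\hat G\to\hat Q\to1$ is exact. In particular, every subgroup of finite index in $N$ contains $N\cap U$ for some $U\unlhd_fG$.

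(ii) If $N$ and $Q$ are good and $N$ is of type $\FP_\infty$, then $G$ is good.

(iii) A group $\Gamma$ is highly residually finite if and only if every extension of a finite group by $\Gamma$ is residually finite.
\end{proposition}

The failure of a group to be good can be measured by the following vector spaces.

\begin{definition}{\rm
For $N\le G$ and a prime $p$, put
$$\HH_p^i(N,G)=\varinjlim_{U\unlhd_fG}H^i(N\cap U,\mathbb F_p),$$
the limit being taken over the restriction maps. We abbreviate $\HH^i_p(G,G)$ to $\HH^i_p(G)$.}
\end{definition}

Notice that $\HH^0_p(N,G)=\mathbb F_p$. The next lemma is a form of Serre's criterion.

\begin{lemma}[Serre]\label{criterion}
A group $G$ is good if and only if $\HH^i_p(G)=0$ for every prime $p$ and every $i\ge1$.
\end{lemma}

\begin{proof}
Suppose $G$ is good. By Shapiro's lemma, so is every $U\unlhd_fG$. Thus a class in $H^i(U,\mathbb F_p)$ is inflated from a finite quotient of $U$. For $i\ge1$ it vanishes on the kernel of that quotient, and hence on the normal core of this kernel in $G$.

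Conversely, suppose the spaces vanish, and let $A$ be a finite $G$-module. A subgroup of finite index acts trivially on $A$, so induction on the order of $A$ gives $\varinjlim_UH^b(U,A)=0$ for $b\ge1$. Consider the direct limit of the Lyndon-Hochschild-Serre spectral sequences of the extensions $U\rightarrowtail G\twoheadrightarrow G/U$. Its $E_2$-page is concentrated in the bottom row, which is $H^*_c(\hat G,A)$. Therefore $G$ is good.
\end{proof}

For an extension with a kernel of finite type, these spaces are related by a spectral sequence whose coefficients are untwisted.

\begin{lemma}\label{ss}
Let $N\rightarrowtail G\twoheadrightarrow Q$ be a group extension with $N$ of type $\FP_\infty(\mathbb F_p)$. Then there is a first quadrant spectral sequence
$$E_2^{ab}=\HH^a_p(Q)\otimes_{\mathbb F_p}\HH^b_p(N,G)\ \Longrightarrow\ \HH_p^{a+b}(G).$$
\end{lemma}

\begin{proof}
For $U\unlhd_fG$, write $N_U=N\cap U$ and $Q_U=UN/N$. The spectral sequences of the extensions $N_U\rightarrowtail U\twoheadrightarrow Q_U$ form a directed system under restriction. Since direct limits are exact, their limit is a first quadrant spectral sequence converging to $\HH^*_p(G)$, with
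$$E_2^{ab}=\varinjlim_UH^a(Q_U,H^b(N_U,\mathbb F_p)).$$
The pairs $(U,U)$ are cofinal among the pairs $(V,U)$ of normal subgroups of finite index with $V\le U$. Hence
\begin{equation}\label{double}
E_2^{ab}=\varinjlim_U\ \varinjlim_{V\le U}H^a(Q_V,H^b(N_U,\mathbb F_p)).
\end{equation}
Fix $U$. As $N_U$ is of type $\FP_\infty(\mathbb F_p)$, the space $H^b(N_U,\mathbb F_p)$ is finite. So $Q_V$ acts trivially on it for all sufficiently small $V$, and for these $V$ we have
$$H^a(Q_V,H^b(N_U,\mathbb F_p))=H^a(Q_V,\mathbb F_p)\otimes H^b(N_U,\mathbb F_p).$$
The groups $Q_V$ are cofinal among the subgroups of finite index in $Q$. The inner limit in (\ref{double}) is therefore $\HH^a_p(Q)\otimes H^b(N_U,\mathbb F_p)$, naturally in $U$. Taking the outer limit completes the proof.
\end{proof}

We can now prove the converse to Proposition \ref{known}(ii).

\begin{theorem}\label{converse}
Let $N\rightarrowtail G\twoheadrightarrow Q$ be a group extension such that $N$ is of type $\FP_\infty$, and $G$ and $Q$ have finite virtual cohomological dimension. Then $G$ is good if and only if $N$ and $Q$ are both good.
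\end{theorem}

\begin{proof}
One implication is Proposition \ref{known}(ii). Assume $G$ is good, and fix a prime $p$. The hypotheses on dimension imply that there is a largest $r$ with $\HH^r_p(Q)\ne0$ and a largest $s$ with $\HH_p^s(N,G)\ne0$. In the spectral sequence of Lemma \ref{ss}, the term $E_2^{rs}$ is a tensor product of nonzero vector spaces. Every differential leaving it ends in a column $a>r$, and every differential arriving at it begins in a row $b>s$. Hence $E_\infty^{rs}=E_2^{rs}\neq0$, and $\HH^{r+s}_p(G)\ne0$. By Lemma \ref{criterion}, this forces $r=s=0$.

Since $p$ was arbitrary, $Q$ is good. Proposition \ref{known}(i) now shows that the subgroups $N\cap U$ are cofinal among the subgroups of finite index in $N$. Thus $\HH^b_p(N)=\HH^b_p(N,G)=0$ for all $p$ and all $b\ge1$, and $N$ is good.
\end{proof}

\begin{corollary}
Let $F\to E\to B$ be a fibration in which each space has the homotopy type of a finite aspherical complex. Then $\pi_1(E)$ is good if and only if $\pi_1(F)$ and $\pi_1(B)$ are good.
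\end{corollary}

In this generality the hypothesis on the dimension of $Q$ cannot be omitted.

\begin{example}{\rm
Consider the extension $\mathbb Z\rightarrowtail\mathbb Q\twoheadrightarrow\mathbb Q/\mathbb Z$. The middle group has cohomological dimension two. It is good, because it has no nontrivial finite quotients and no cohomology with finite coefficients in positive dimensions. The quotient also has trivial profinite completion, but $H^2(\mathbb Q/\mathbb Z,\mathbb F_p)\ne0$.}
\end{example}

\section{Normal subgroups with nonzero $L^2$-homology}

Throughout this section $G$ is a finitely generated group, $N\unlhd G$ and $Q=G/N$. For a right $kG$-module $M$, the group $G$ acts on $H_j(N,M)$, naturally in $M$, and the action factors through $Q$; see \cite[III.8]{brown}. We aim to detect the elements of $Q$ by taking $M=k[G/U]$ with $U\unlhd_fG$.

We will first detect them using a much larger coefficient ring, and then approximate. Two kinds of rings are needed, and the following definition isolates what they have in common. Recall that all modules over a von Neumann regular ring are flat. Moreover, over such a ring, the kernel, image and cokernel of a map of finitely generated projective modules are finitely generated projective. If $A$ is a matrix over $kG$ and $U\unlhd_fG$, we let $\rk_UA$ be the $k$-dimension of the image of the induced map of free $k[G/U]$-modules, divided by $[G:U]$.

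\begin{definition}{\rm
Let $\mathcal F$ be a family of normal subgroups of finite index in $G$. An \emph{$\mathcal F$-envelope} of $(G,N)$ is a von Neumann regular ring $R_G$ containing $kG$, together with a von Neumann regular subring $R_N$ containing $kN$, subject to three conditions.

(E1) We have $gR_Ng^{-1}=R_N$ for all $g\in G$, and the sum $\sum_ttR_N$ over a transversal to $N$ in $G$ is direct.

(E2) There is an additive real-valued function $\dim$ on finitely generated projective left $R_G$-modules which is positive on nonzero modules. For a matrix $A$ over $kG$, we write $\rk A$ for the dimension of its image over $R_G$.

(E3) For any matrices $A_1,\dots,A_m$ over $kG$ and any $\epsilon>0$, there exists $U\in\mathcal F$ such that $|\rk A_i-\rk_UA_i|<\epsilon$ for $1\le i\le m$.}
\end{definition}

The first example is the algebra $\mathcal U(G)$ of operators affiliated to the group von Neumann algebra $\mathcal N(G)$.

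\begin{lemma}[L\"uck]\label{affiliated}
Assume $G$ is residually finite and $k=\mathbb Q$. Let $\mathcal F$ consist of all normal subgroups of finite index. Then $\mathcal U(N)\subseteq\mathcal U(G)$ is an $\mathcal F$-envelope.
\end{lemma}

\begin{proof}
Regularity and (E2) are proved in \cite[Chapter 8]{luckbook}, where it is also shown that $\mathcal U(N)$ is the Ore localization of $\mathcal N(N)$ at its non-zero-divisors. The subring $\mathcal U(N)$ is invariant under conjugation because $N$ is normal. Suppose $\sum t_ix_i=0$, where $x_i\in\mathcal U(N)$ and the $t_i$ lie in distinct cosets of $N$. Choose a non-zero-divisor $s\in\mathcal N(N)$ with $x_is\in\mathcal N(N)$ for all $i$. Viewed in $\ell^2(G)$, the elements $t_ix_is$ have disjoint supports, so they all vanish. Thus each $x_i=0$, proving (E1). Finally, (E3) is the approximation theorem \cite{luck}, applied along a descending chain in $\mathcal F$ with trivial intersection.
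\end{proof}

For the second example, suppose $G$ is residually torsion-free nilpotent. Let $G_c$ be the isolator of the $c$th term of its lower central series. Then $\bigcap_cG_c=1$, and $G_c/G_{c+1}$ is free abelian and central in $G/G_{c+1}$. Ordering these factors gives lexicographic bi-invariant orders on $G$ and on each $G/G_c$, for which the quotient maps preserve $\le$. For a bi-ordered group $\Gamma$, let $k((\Gamma))$ be the Mal'cev-Neumann division ring of formal series with well-ordered support. We give $N$ the order induced from $G$.

\begin{lemma}\label{mn}
Assume $G$ is residually torsion-free nilpotent. Let $p$ be any prime, and let $\mathcal F$ consist of the normal subgroups of $p$-power index. Then $k((N))\subseteq k((G))$ is an $\mathcal F$-envelope.
\end{lemma}

\begin{proof}
Condition (E1) follows from bi-invariance and a comparison of supports, and (E2) holds for the usual dimension over a division ring.

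Condition (E3) is also known (compare \cite{jz}); we recall the argument, which uses an idea of A. Eizenbud and A. Lichtman \cite{el}. Let $S_c$ be the subring of $k((G))$ consisting of the series whose support meets each coset of $G_c$ in a finite set. Then $kG\subseteq S_c\subseteq S_{c+1}$. Summing coefficients over cosets defines a ring homomorphism $S_c\to k((G/G_c))$.

The union $S=\bigcup_cS_c$ is a division ring. To see this, let $0\ne x\in S_c$, with leading term $ag$. Only finitely many elements of the support of $x$ lie in $gG_c$, so for some $c'\ge c$ the only one in $gG_{c'}$ is $g$. Then $x=ag(1-y)$, where $y\in S_{c'}$ is supported on cosets that are strictly positive in $G/G_{c'}$. Hence $\sum_{i\ge0}y^i$ belongs to $S_{c'}$, and so does $x^{-1}$.

Let $A$ be a matrix over $kG$ of rank $r$. There are invertible matrices $X,Y$ over $S$ such that $XAY$ consists of an $r\times r$ identity block and zeros. For large $c$, the matrices $X^{\pm1}$ and $Y^{\pm1}$ have entries in $S_c$. Therefore the image of $A$ has rank $r$ over $k((G/G_c))$, and hence over the Ore division ring of $k[G/G_c]$. Choose $c$ so that this holds for each of the given matrices.

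The finitely generated torsion-free nilpotent group $G/G_c$ is residually $p$ \cite{gruenberg}. By \cite[Theorem 0.2]{lls}, the rank over its Ore division ring is the limit of the normalized ranks along any descending chain of normal subgroups of finite index with trivial intersection. Taking a chain of $p$-power index proves (E3).
\end{proof}

The following proposition is the main step of this section.

\begin{proposition}\label{faithful}
Let $R_N\subseteq R_G$ be an $\mathcal F$-envelope of $(G,N)$. Assume that $N$ is of type $\FP_{j+1}(k)$ and that $H_j(N,R_N)\ne0$. Then, for every $g\in G-N$, there exists $U\in\mathcal F$ such that $g$ acts nontrivially on $H_j(N,k[G/U])$.
\end{proposition}

\begin{proof}
Let $P_*$ be a free resolution of $k$ over $kN$ that is finitely generated in dimensions at most $j+1$. Choose a $k$-linear chain map $\tau:P_*\to P_*$ lifting the identity of $k$ and satisfying $\tau(nv)=gng^{-1}\tau(v)$ for $n\in N$. For any right $kG$-module $M$, the action of $g$ on $H_*(N,M)$ is induced by the chain map
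\begin{equation}\label{action}
m\otimes v\longmapsto mg^{-1}\otimes\tau(v)
\end{equation}
of $M\otimes_{kN}P_*$. When $M=kG$, this is an endomorphism $f$ of the complex $C_*=kG\otimes_{kN}P_*$ of free left $kG$-modules. In general it is the map $1\otimes f$ of $M\otimes_{kG}C_*$.

First we show that $g$ acts nontrivially on $H_j(N,R_G)$. By (E1), the sum $T=\bigoplus_ttR_N$ is a right $kG$-submodule of $R_G$, and
$$H_j(N,T)=\bigoplus_tH_j(N,tR_N).$$
Each summand is isomorphic to $H_j(N,R_N)$ and is thus nonzero. By (\ref{action}), the element $g$ carries the summand of the coset $tN$ onto that of the different coset $tg^{-1}N$. So $g$ acts nontrivially on $H_j(N,T)$. Since $R_N$ is regular, for right $R_N$-modules $M$ we have
$$H_j(N,M)=M\otimes_{R_N}H_j(N,R_N),$$
and this is an exact functor of $M$. Consequently the $G$-equivariant map $H_j(N,T)\to H_j(N,R_G)$ is injective, and our assertion follows. By (E2), the image of $g-1$ on $H_j(N,R_G)$ has dimension $\delta>0$.

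Next we express $\delta$ in terms of matrices over $kG$. Let $d_i:C_i\to C_{i-1}$ be the boundary map, and define
$$\Phi:C_j\oplus C_{j+1}\to C_j\oplus C_{j-1},\qquad \Phi(x,y)=\big((f-1)x+d_{j+1}y,\ d_jx\big).$$
Extend scalars to $R_G$, and write $Z_i$ and $B_i$ for the cycles and boundaries. The image of $\Phi$ projects onto $B_{j-1}$, with kernel $(f-1)Z_j+B_j$. This kernel is an extension of $B_j$ by the image of $g-1$ on homology. Hence
$$\delta=\rk\Phi-\rk d_j-\rk d_{j+1}.$$
The same computation over $k[G/U]$ shows that
$$\frac{\dim_k\,(g-1)H_j(N,k[G/U])}{[G:U]}=\rk_U\Phi-\rk_Ud_j-\rk_Ud_{j+1}.$$
Apply (E3) to these three matrices with $\epsilon=\delta/3$. For the resulting $U\in\mathcal F$, the right-hand side is positive.
\end{proof}

The first envelope now gives a result on arbitrary finitely generated residually finite groups. We write $b_j^{(2)}$ for the $j$th $L^2$-Betti number.

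\begin{theorem}\label{l2}
Let $G$ be a finitely generated residually finite group, and let $N$ be a normal subgroup of type $\FP_{j+1}(\mathbb Q)$ with $b_j^{(2)}(N)\ne0$. Then $G/N$ is residually finite.
\end{theorem}

\begin{proof}
The number $b^{(2)}_j(N)$ is the dimension of $H_j(N,\mathcal U(N))$, so this module is nonzero. By Lemma \ref{affiliated} and Proposition \ref{faithful}, the representations of $G/N$ on the spaces $H_j(N,\mathbb Q[G/U])$ have trivial common kernel. These spaces are finite-dimensional, and finitely generated linear groups are residually finite by Mal'cev's theorem.
\end{proof}

\begin{corollary}\label{threshold}
Let $G$ be a finitely generated residually finite group with $b_n^{(2)}(G)\ne0$. Then every normal subgroup of type $\FP_n(\mathbb Q)$ is closed in the profinite topology of $G$.
\end{corollary}

\begin{proof}
Let $N$ be such a subgroup, which we may assume has infinite index. Its $n$th $L^2$-Betti number is finite. If all the lower ones vanished, then a theorem of R. Sauer and A. Thom \cite[Corollary 1.8]{st} would give $b^{(2)}_n(G)=0$. Therefore $b^{(2)}_j(N)\ne0$ for some $j<n$, and Theorem \ref{l2} applies.
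\end{proof}

For example, every normal subgroup of type $\FP_n$ in a lattice in $\mathrm{PU}(n,1)$ or $\mathrm{PO}(2n,1)$ is closed.

\begin{remark}{\rm
For $n=2$, finite generation does not suffice in Corollary \ref{threshold}. Apply the construction of \cite{rips} to a finitely presented group that is not residually finite. The resulting small cancellation group is residually finite by \cite{wise,agol}. It has an aspherical presentation with positive Euler characteristic, so its second $L^2$-Betti number is nonzero. The kernel is finitely generated but not closed.}
\end{remark}

The second envelope is available in positive characteristic, where it yields more.

\begin{theorem}\label{modp}
Let $G$ be a finitely generated residually torsion-free nilpotent group. Let $N$ be a normal subgroup of type $\FP_{j+1}(k)$ with $H_j(N,k((N)))\ne0$. Then $G/N$ is residually finite. If $k=\mathbb F_p$, then $G/N$ is virtually residually $p$.
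\end{theorem}

\begin{proof}
When $k=\mathbb Q$, argue as for Theorem \ref{l2}, using Lemma \ref{mn} with any prime. Suppose $k=\mathbb F_p$. Let $Q_0\unlhd_fQ$ be the kernel of the action of $Q$ on the finite group $H_j(N,\mathbb F_p)$.

If $U\unlhd G$ has $p$-power index, then $\mathbb F_p[G/U]$ has a series of $G$-submodules whose factors are the trivial module $\mathbb F_p$. The long exact homology sequences are $Q$-equivariant. Hence $H_j(N,\mathbb F_p[G/U])$ has a $Q$-invariant series whose factors are subquotients of $H_j(N,\mathbb F_p)$. So $Q_0$ acts on this finite vector space unipotently, and therefore through a finite $p$-group. By Lemma \ref{mn} and Proposition \ref{faithful}, these actions have trivial common kernel. Thus $Q_0$ is residually $p$.
\end{proof}

\section{Quotients of special groups that are highly residually finite}

We call a group \emph{virtually special} if it has a subgroup of finite index that embeds in a right-angled Artin group. It is \emph{virtually compact special} if it has a subgroup of finite index that is the fundamental group of a compact special cube complex. A group of the second kind is finitely presented and is virtually a retract of a finite-index subgroup of a right-angled Artin group \cite{hw}. It is therefore good by Lorensen's theorem; see \cite{mz}.

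A group $G$ is \emph{RFRS} if it has a chain $G=G_0\ge G_1\ge\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i,\mathbb Q)$ for every $i$. This property passes to subgroups. Right-angled Artin groups have finite cohomological dimension, are residually torsion-free nilpotent \cite{dk}, and are virtually RFRS \cite{agolrfrs}.

For a homomorphism $\psi:H\to\mathbb R$, let $\widehat{kH}^\psi$ be the \emph{Novikov ring}. It consists of the formal series over $H$ whose support meets $\psi^{-1}((-\infty,t])$ in a finite set for every real $t$. If $G$ is RFRS, then $kG$ embeds in a division ring $\mathcal D_{kG}$, called its Hughes-free division ring \cite{jz}. If $G$ is also bi-ordered, then $\mathcal D_{kG}$ is the division subring of $k((G))$ generated by $kG$; see \cite[Section 3]{os}.

We require two known theorems. The first is \cite[Theorem 5.2]{kielak} for $k=\mathbb Q$. It was extended to other fields in the appendix of \cite{jz}; see also \cite{fisher,os}. It matters for us that it concerns arbitrary complexes, and not only resolutions of the trivial module.

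\begin{theorem}[Kielak, Jaikin-Zapirain]\label{kielak}
Let $G$ be a finitely generated RFRS group and $n\ge0$. Let $C_*$ be a nonnegative chain complex of finitely generated free $kG$-modules such that $H_i(\mathcal D_{kG}\otimes_{kG}C_*)=0$ for $i\le n$. Then there exist $H\le_fG$ and a nonempty open set $O=-O$ in $\operatorname{Hom}(H,\mathbb R)$ such that
$$H_i(\widehat{kH}^\psi\otimes_{kH}C_*)=0\qquad\text{for all $i\le n$ and all $\psi\in O$.}$$
\end{theorem}

The second combines work of R. Bieri and B. Renz \cite{bierirenz}, J-C. Sikorav and P. Schweitzer. For coefficients in $k$, see \cite[Sections 5 and 6]{fisher}.

\begin{theorem}[Bieri, Renz, Sikorav, Schweitzer, Fisher]\label{sikorav}
Let $K$ be a group of type $\FP_n(k)$ and $\psi:K\to\mathbb Z$ a nonzero homomorphism. If $H_i(K,\widehat{kK}^{\psi})=H_i(K,\widehat{kK}^{-\psi})=0$ for $i\le n$, then $\Ker\psi$ is of type $\FP_n(k)$.
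\end{theorem}

Applied to $N$ alone, these theorems give a fibration of a finite-index subgroup of $N$, but its kernel need not have a normalizer of finite index in $G$. We therefore apply the first theorem to a complex induced up to $G$.

\begin{lemma}\label{fibre}
Let $G$ be a finitely generated group that is RFRS, residually torsion-free nilpotent and of finite cohomological dimension. Let $N$ be a normal subgroup of type $\FP_\infty(k)$ such that $H_j(N,k((N)))=0$ for all $j$. Then there exist $H\le_fG$ and a homomorphism $\psi:H\to\mathbb Z$ with the following properties.

(i) The restriction of $\psi$ to $N\cap H$ is nonzero.

(ii) The group $N_1=N\cap\Ker\psi$ is of type $\FP_\infty(k)$, and $\cd_kN_1<\cd_kN$.
\end{lemma}

\begin{proof}
Put $n=\cd_kN$. Let $P_*$ be a resolution of $k$ by finitely generated free $kN$-modules, and set $C_*=kG\otimes_{kN}P_*$. We have
$$H_j\big(k((G))\otimes_{kG}C_*\big)=k((G))\otimes_{k((N))}H_j\big(N,k((N))\big)=0$$
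for all $j$. Since $\mathcal D_{kG}$ is a division subring of $k((G))$, the complex $\mathcal D_{kG}\otimes_{kG}C_*$ is acyclic too. Let $H$ and $O$ be as in Theorem \ref{kielak}. The set $O$ contains a rational point, and multiplying a character by a positive integer does not change its Novikov ring. We thus obtain $\psi:H\to\mathbb Z$ such that
$$H_i(\widehat{kH}^{\pm\psi}\otimes_{kH}C_*)=0\qquad\text{for $i\le n$.}$$

Let $K=N\cap H$. As a $(kH,kN)$-bimodule, $k[HN]\cong kH\otimes_{kK}kN$ is a direct summand of $kG$. Hence $kH\otimes_{kK}P_*$ is a direct summand of $C_*$ over $kH$. As $P_*$ is a free resolution of $k$ over $kK$, it follows that $H_i(K,\widehat{kH}^{\pm\psi})=0$ for $i\le n$. Now split each series into its part supported on $K$ and its part supported on $H-K$. This exhibits $\widehat{kK}^{\pm\psi}$ as a direct summand of the right $kK$-module $\widehat{kH}^{\pm\psi}$. Therefore
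\begin{equation}\label{nov}
H_i(K,\widehat{kK}^{\pm\psi})=0\qquad\text{for $i\le n$.}
\end{equation}

If $\psi$ vanished on $K$, then $\widehat{kK}^\psi$ would equal $kK$, and $H_0(K,kK)=k$ would contradict (\ref{nov}). This proves (i). By Theorem \ref{sikorav}, the group $N_1$ is of type $\FP_n(k)$. Since $\cd_kN_1\le n$, the trivial $kN_1$-module has a finite resolution by finitely generated projective modules. In particular, $N_1$ is of type $\FP_\infty(k)$.

Finally, let $e=\cd_kN_1$, so that $H^e(N_1,kN_1)\ne0$. The space $H^e(N_1,kK)$ is a direct sum of copies of $H^e(N_1,kN_1)$, permuted regularly by $K/N_1\cong\mathbb Z$. Its space of coinvariants is therefore nonzero, and by the Wang sequence this space is $H^{e+1}(K,kK)$. Thus $e+1\le\cd_kK\le n$, proving (ii).
\end{proof}

This lemma and Theorem \ref{modp} together cover all cases.

\begin{theorem}\label{rf}
Let $G$ be a finitely generated virtually special group, and let $N$ be a normal subgroup of type $\FP_\infty(k)$. Then $G/N$ is residually finite. If $k=\mathbb F_p$, then $G/N$ is virtually residually $p$.
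\end{theorem}

\begin{proof}
Let $\mathfrak X$ be the class of residually finite groups if $k=\mathbb Q$, and the class of virtually residually $p$ groups if $k=\mathbb F_p$. In both cases $\mathfrak X$ is closed under passing to subgroups and to overgroups of finite index. We may therefore replace $G$ by a subgroup of finite index, and $N$ by its intersection with that subgroup. So assume that $G$ is RFRS, residually torsion-free nilpotent and of finite cohomological dimension.

We prove that $G/N\in\mathfrak X$ for all such pairs by induction on $\cd_kN$. If $H_j(N,k((N)))\neq0$ for some $j$, then Theorem \ref{modp} applies. This includes the case $\cd_kN=0$, in which $N$ is trivial. Otherwise, take $H$, $\psi$ and $N_1$ from Lemma \ref{fibre}, and put $K=N\cap H$. The group $N_1=K\cap\Ker\psi$ is normal in $H$, so the inductive hypothesis gives $H/N_1\in\mathfrak X$.

The map $h\mapsto(hK,\psi(h))$ identifies $H/N_1$ with a subgroup $L$ of $(H/K)\times\mathbb Z$. This subgroup projects onto $H/K$ and contains $1\times\psi(K)$, where $\psi(K)\ne0$. Hence $L$ has finite index in the product. The intersection of $L$ with the factor $H/K$ therefore has finite index in $H/K$, and it belongs to $\mathfrak X$. As $H/K\cong HN/N$ has finite index in $G/N$, we conclude that $G/N\in\mathfrak X$.
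\end{proof}

Applying Theorem \ref{rf} to the finite extensions of $G$ strengthens its conclusion.

\begin{theorem}\label{hrf}
Let $G$ be a finitely generated virtually special group in $\mathcal A_2$, and let $N$ be a normal subgroup of type $\FP_\infty(k)$. Then $G/N$ is highly residually finite.
\end{theorem}

\begin{proof}
Put $Q=G/N$, and let $F\rightarrowtail E\twoheadrightarrow Q$ be an extension with $F$ finite. The pullback $\Gamma=G\times_QE$ is an extension of $F$ by $G$. Since $G$ is highly residually finite, $\Gamma$ is residually finite. So some subgroup of finite index in $\Gamma$ meets $F$ trivially, and thus embeds in $G$. It follows that $\Gamma$ is a finitely generated virtually special group.

The projection $\Gamma\to E$ is surjective with kernel isomorphic to $N$. By Theorem \ref{rf}, the group $E$ is residually finite. Proposition \ref{known}(iii) completes the proof.
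\end{proof}

We can now assemble the theorem stated in the introduction.

\begin{theorem}\label{main}
Let $N\rightarrowtail G\twoheadrightarrow Q$ be a group extension in which $G$ is virtually compact special and $N$ is of type $\FP_\infty$. Then $Q$ is highly residually finite, virtually residually $p$ for every prime $p$, and virtually torsion-free. The subgroup $N$ is closed, and $1\to\hat N\to\hat G\to\hat Q\to1$ is exact. If $Q$ has finite virtual cohomological dimension, then $N$ and $Q$ are good.
\end{theorem}

\begin{proof}
The group $G$ is finitely generated, good and of finite virtual cohomological dimension. Theorems \ref{rf} and \ref{hrf} give the first two properties of $Q$. Intersecting a residually $2$ subgroup of finite index with a residually $3$ subgroup of finite index gives a torsion-free one. The subgroup $N$ is closed because $Q$ is residually finite, and exactness follows from Proposition \ref{known}(i). The last assertion is Theorem \ref{converse}.
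\end{proof}

Two consequences bring out the contrast with the Rips construction.

\begin{corollary}
A normal subgroup of type $\FP_\infty$ in a virtually compact special group has solvable membership problem.
\end{corollary}

\begin{proof}
The quotient is finitely presented and residually finite, so it has solvable word problem.
\end{proof}

\begin{corollary}
Let $Q$ be Higman's group, the Baumslag-Solitar group $\mathrm{BS}(2,3)$, or $\mathrm{Sp}_{2g}(\mathbb Z)$ with $g\ge2$. If a virtually compact special group maps onto $Q$, then the kernel is not of type $\FP_\infty$.
\end{corollary}

\begin{proof}
The first two groups are not residually finite. The third has a finite central extension that is not residually finite \cite{deligne}.
\end{proof}

Specialness cannot be weakened to linearity in Theorem \ref{rf}. The example of P. Hall discussed in \cite[Section 2]{lorensen} is a finitely generated linear group with an infinite cyclic central subgroup whose quotient is not hopfian, and hence not residually finite.

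We end with two questions that our methods leave open. First, we do not know whether the quotient in Theorem \ref{main} always has finite virtual cohomological dimension. If it does, then $N$ and $Q$ are good without any further hypothesis. Second, we do not know whether $Q$ is itself virtually special, or even virtually RFRS.

\end{document}
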